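\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diag}{diag}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\Ad}{\mathbb A}
\newcommand{\bG}{\mathbf G}
\newcommand{\defined}[1]{\underline{#1}}

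\begin{document}

\title{Stiefel--Whitney classes of flat bundles over finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deligne and Sullivan proved that a flat complex vector bundle over a finite complex becomes trivial on a finite cover. Millson showed that this fails for flat real bundles: the second Stiefel--Whitney class can be nonzero on every finite cover.

We determine which mod $2$ characteristic classes of flat real bundles can always be killed by a finite cover. They form the ideal generated by the odd Stiefel--Whitney classes and the squares of the even ones. Every class outside this ideal is nonzero on every finite-index subgroup of $\SL_n(\ZZ[1/2])$, for $n$ large. We also construct closed affine manifolds with no spin finite cover, and in particular with no parallelizable one.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

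Let $V$ be a flat real vector bundle over a connected finite CW complex $K$. A characteristic class
$$\xi \in H^*(BO;\FF_2) = \FF_2[w_1,w_2,w_3,\ldots]$$
is \emph{virtually zero} on $V$ if $\xi(V)$ pulls back to zero on some finite cover of $K$. The problem solved in this paper is to find the classes which are virtually zero on every flat bundle.

The complex version of the problem was settled by Deligne and Sullivan \cite{DS}: a flat complex bundle becomes trivial on a finite cover. Applied to $V\otimes\CC$, their theorem disposes of the Pontryagin classes, and so of the analogous problem modulo an odd prime. It also disposes of the squares $w_i^2$, while $w_1$ dies on the orientation cover. In the other direction, Millson \cite{Mil} used the congruence subgroup property to find a flat bundle on which $w_2$ is not virtually zero; Deligne's central extensions \cite{Del} are closely related. Products of Millson's example give the same conclusion for each $w_{2k}$. But the cycles obtained in this way are products of surfaces, on which classes like $w_3$, $w_5$ and $w_6+w_2w_4$ vanish. As far as we know, the fate of such classes has remained open.

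We prove in Theorem \ref{Main} that $\xi$ is virtually zero on every flat bundle \textbf{if and only if} it lies in the ideal
$$J = \left( w_1,\ w_3,\ w_5,\ \ldots,\ w_2^2,\ w_4^2,\ w_6^2,\ \ldots \right).$$
Thus $w_3$ and $w_5$ can always be killed, and $w_6+w_2w_4$ cannot. The quotient by $J$ is the exterior algebra on the even classes, which is the mod $2$ cohomology of $Sp/U$. The relations known before cut out the larger exterior algebra on $w_2,w_3,w_4,\ldots$, the cohomology of $SU/SO$.

Section \ref{Vanish} shows that the classes in $J$ are virtually zero. The tool is Grothendieck's \'etale Chern class \cite{Gro} of a representation over a ring $A$ of $S$-integers. Its components in $H^0_\et(A)$ and $H^1_\et(A)$ are detected at finitely many primes, so they vanish on a congruence subgroup. At a real place, these two components give the two families of generators of $J$. The use of reduction modulo primes follows Grothendieck and Deligne--Sullivan.

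Section \ref{Stable} shows that there are no further relations on the congruence subgroups of the stable group $\SL(\ZZ[1/2])$. We compare such a subgroup with a homotopy fibre in algebraic K-theory, as in the work of Charney \cite{Cha} and Calegari \cite{Cal}. In that fibre, Millson's class can be multiplied by the sign character of $\ZZ/2$, although the congruence subgroup itself has no torsion. This produces enough cycles. Section \ref{Survive} descends from the stable group to a rank which is independent of the level, by a theorem of Gan and Li \cite{GL}, and completes the proof.

Section \ref{Affine} turns to the tangent bundles of closed affine manifolds. By Bieberbach's theorem, a closed flat Riemannian manifold has a parallelizable finite cover. Goldman and Hirsch \cite{GH} extended this to closed affine manifolds with solvable fundamental group. If it held for all closed affine manifolds, Chern's conjecture on their Euler characteristic would follow. We show that it does not: Theorem \ref{NotSpin} gives a closed affine manifold of dimension $24$ with no spin finite cover. It follows that $w_i$ is virtually zero on all closed affine manifolds if and only if $i$ is odd. The arithmetic input here is Deligne's argument \cite{Del}, with the computation of the metaplectic kernel by Prasad and Rapinchuk \cite{PR1}.

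\section*{Preliminaries}

Homology and cohomology, including \'etale cohomology, have coefficients in $\FF_2$. We write $w = w_\ev + w_\odd$ for the total Stiefel--Whitney class, where
$$w_\ev = 1+w_2+w_4+\cdots, \qquad w_\odd = w_1+w_3+w_5+\cdots.$$
For a finite set $I$ of positive integers, put $w_{2I} = \prod_{i\in I} w_{2i}$. The ideal $J$ is homogeneous, and the monomials $w_{2I}$ form a basis of $H^*(BO)/J$.

A representation $\rho\colon \pi\to\GL_n(\RR)$ of a discrete group gives a flat bundle on $B\pi$, and we write $\xi(\rho)\in H^*(\pi)$ for its characteristic classes. A flat bundle on $K$ is pulled back from $B\pi_1(K)$. When $\pi$ is given as a group of real matrices, we say that $\xi$ \defined{vanishes on $\pi$} if $\xi(\rho)=0$ for the inclusion $\rho$.

For a commutative ring $A$ and an integer $m$, write $\GL_n(A,m)$ and $\SL_n(A,m)$ for the kernels of reduction modulo $m$. When the subscript is omitted, we mean the union over all $n$. Cohomology with field coefficients is dual to homology, so a class vanishes on such a union if and only if it vanishes on each term.

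We use Quillen's plus construction as in \cite[Chapter IV]{Wei}. For $A=\ZZ[1/2]$ or $\ZZ/m$, the group $\SL(A)$ is perfect and is generated by the elementary matrices $e_{ij}(a)$. The map $B\SL(A)\to B\SL(A)^+$ has acyclic homotopy fibre, and its target is a simply connected infinite loop space with $\pi_2 = K_2(A)$. For odd $m$, the natural maps
$$B\SL(\ZZ/m)^+ \longleftarrow B\SL(\ZZ[1/2])^+ \longrightarrow BSO$$
are infinite loop maps, where $BSO$ carries the Whitney sum. Hence they induce homomorphisms between the abelian groups $[Z,-]$ of homotopy classes, for every finite complex $Z$.

\section{The classes which vanish}
\label{Vanish}

\subsection{\'Etale Chern classes}

Let $A$ be a commutative ring containing $1/2$, and let $\rho\colon\pi\to\GL_n(A)$ be a representation. Grothendieck \cite{Gro} defines Chern classes
$$c_k(\rho)\in H^{2k}(\Spec A,\pi), \qquad k\geq 1,$$
in the equivariant \'etale cohomology of $\Spec A$ with trivial $\pi$-action. They are pulled back from universal classes on the simplicial scheme $B_\bullet\GL_n$. They are natural in $A$ and in $\pi$, they satisfy the Whitney formula, and they vanish if $\rho$ is trivial. When $n=1$, the class $c_1(\rho)$ is the Kummer coboundary of the equivariant line bundle defined by $\rho$.

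The slant product with $c_k(\rho)$ gives homomorphisms
$$c_{k,i}(\rho)\colon H_{2k-i}(\pi)\to H^i_\et(A),$$
again natural in $A$ and $\pi$; see \cite[\S II]{Sou}. Only $i=0$ and $i=1$ will be needed.

\subsection{The real place}

Take $A=\RR$ and write $C=\Gal(\CC/\RR)$. Then $H^*_\et(\RR)=H^*(C)=\FF_2[t]$ with $t$ of degree one, and
$$H^*(\Spec\RR,\pi) = H^*(C\times\pi) = H^*(\pi)[t].$$
The following computation is essentially Kahn's formula for the equivariant Chern classes of a complexified bundle \cite{Kah}. We include the part that we need.

\begin{proposition}
\label{RealPlace}
For every representation $\rho\colon\pi\to\GL_n(\RR)$, the total Chern class satisfies
$$c(\rho)\equiv w(\rho)^2 + t\cdot w_\ev(\rho)\,w_\odd(\rho) \pmod{t^2}.$$
\end{proposition}
\proof
The \'etale cohomology of a scheme locally of finite type over $\RR$ is naturally the $C$-equivariant cohomology of its complex points \cite{Cox}. The same then holds for simplicial schemes. On complex points, the classifying map $B\pi\to B\GL_n(\CC)$ factors through $B\GL_n(\RR)$, on which $C$ acts trivially. So $c(\rho)$ is the pullback of a class in
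$$H^*(BC\times B\GL_n(\RR)) = \FF_2[t,w_1,\ldots,w_n]$$
which does not depend on $\rho$. This ring injects into $H^*(C\times D)$, where $D=\{\pm1\}^n$ is the group of diagonal sign matrices. It therefore suffices to treat the inclusion of $D$.

Let $x_j\colon D\to\{0,1\}$ be such that the $j$-th diagonal entry is $\chi_j=(-1)^{x_j}$. The cochain $b=(\sqrt{-1})^{x_j}$ on $C\times D$ is a square root of $\chi_j$, and its coboundary is
$$(g,h)\mapsto \frac{g(b(h))\cdot b(g)}{b(gh)} = (-1)^{t(g)x_j(h)+x_j(g)x_j(h)}.$$
Hence $c_1(\chi_j)=tx_j+x_j^2$. By the Whitney formula,
$$c = \prod_{j=1}^n (1+x_j^2+tx_j), \qquad w=\prod_{j=1}^n(1+x_j).$$
We conclude by induction on $n$. Adjoining a variable $x$ multiplies $w^2$ by $1+x^2$, and replaces $w_\ev w_\odd$ by
$$(w_\ev+xw_\odd)(w_\odd+xw_\ev) = (1+x^2)\,w_\ev w_\odd + x\,w^2.$$
Thus $w^2+t\,w_\ev w_\odd$ is multiplied by $1+x^2+tx$, modulo $t^2$.
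\qed

\begin{corollary}
\label{Criterion}
If $c_{k,0}(\rho)=0$ and $c_{k,1}(\rho)=0$ for all $k\geq1$, then $\xi(\rho)=0$ for all $\xi\in J$.
\end{corollary}
\proof
The first condition says that $w_k(\rho)^2=0$ for all $k \geq 1$. The second says that $w_\ev(\rho)w_\odd(\rho)=0$. If some odd class were nonzero, the one of least degree would be a homogeneous component of this product. So all odd classes vanish.
\qed

\subsection{The finite places}

Let $F\subset\RR$ be a number field, and let $A=\mathcal O_F[1/2N]$ for a positive integer $N$. The nonzero elements of $H^1_\et(A)$ correspond to the quadratic extensions of $F$ which are unramified at the primes of $A$. There are finitely many of these, and each has infinitely many inert primes. So there is a finite nonempty set $T$ of maximal ideals of $A$ for which the localization maps
\begin{equation}
\label{Loc}
H^i_\et(A)\to\bigoplus_{\mathfrak p\in T}H^i_\et(A/\mathfrak p), \qquad i=0,1,
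\end{equation}
are injective. We call such a set \defined{detecting}.

\begin{proposition}
\label{Congruence}
Suppose that $\rho\colon\pi\to\GL_n(A)$ is trivial modulo every prime in a detecting set. View $\rho$ as a real representation. Then $\xi(\rho)=0$ for all $\xi\in J$.
\end{proposition}
\proof
Let $z\in H_{2k-i}(\pi)$, with $i=0$ or $1$. By naturality, the image of $c_{k,i}(\rho)(z)$ in $H^i_\et(A/\mathfrak p)$ is computed from $\rho$ modulo $\mathfrak p$. It is therefore zero for every $\mathfrak p$ in the detecting set. The injectivity of \eqref{Loc} gives $c_{k,i}(\rho)(z)=0$ in $H^i_\et(A)$, and so also in $H^i_\et(\RR)$. Now apply Corollary \ref{Criterion}.
\qed

\begin{corollary}
\label{Fifteen}
Every class in $J$ vanishes on $\GL_n(\ZZ[1/2],15)$.
\end{corollary}
\proof
The quadratic fields unramified at all odd primes are $\QQ(\sqrt{-1})$, $\QQ(\sqrt2)$ and $\QQ(\sqrt{-2})$. The prime $3$ is inert in the first two, and $5$ is inert in the third. So $\{3,5\}$ is a detecting set.
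\qed

\begin{thm}
\label{Upper}
Let $\pi$ be a finitely generated group and $\rho\colon\pi\to\GL_n(\RR)$ a representation. There is a subgroup $\pi'\subset\pi$ of finite index such that $\xi(\rho|_{\pi'})=0$ for all $\xi\in J$.
\end{thm}
\proof
The space $\Hom(\pi,\GL_n(\RR))$ is a real algebraic set defined over $\QQ$. Each of its connected components is path connected, and contains a point with algebraic coordinates \cite[Chapters 2 and 5]{BCR}. A path of representations gives a homotopy of maps $B\pi\to B\GL_n(\RR)$, so it does not change characteristic classes. We may therefore assume that $\rho$ has algebraic entries.

Since $\pi$ is finitely generated, $\rho$ then takes values in $\GL_n(A)$ for a ring $A$ as above. Choose a detecting set $T$, and let $\pi'$ be the kernel of $\pi\to\prod_{\mathfrak p\in T}\GL_n(A/\mathfrak p)$. Proposition \ref{Congruence} applies to $\pi'$.
\qed

\section{Congruence subgroups, stable case}
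\label{Stable}

In this section and the next, $A=\ZZ[1/2]$. Fix an odd integer $m\geq3$, and consider the short exact sequence
$$1\to N\to G\to Q\to 1, \qquad N=\SL(A,m),\quad G=\SL(A),\quad Q=\SL(\ZZ/m).$$
Write $N_n=\SL_n(A,m)$. Our aim is to show that no class outside $J$ vanishes on $N$.

\subsection{Comparison with K-theory}

The next two statements are a case of excision in K-theory away from the level; compare \cite{Cha}. Since $2$ is invertible in $A$, they have short direct proofs.

\begin{lemma}
\label{TrivialAction}
The conjugation action of $G$ on $H_*(N)$ is trivial.
\end{lemma}
\proof
Let $z\in H_*(N)$. It suffices to show that each $e_{ij}(a)$ fixes $z$. Choose $n\geq i,j$ so that $z$ comes from $N_n$. As $e_{ij}(a)$ is the commutator of $e_{i,n+1}(a)$ and $e_{n+1,j}(1)$, it suffices to treat these two matrices.

Consider the group
$$P=\left\{\begin{pmatrix} g& v\\ 0&1\end{pmatrix} : g\in N_n,\ v\in (mA)^n\right\}\subset N.$$
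The abelian group $(mA)^n$ is uniquely $2$-divisible, so its mod $2$ homology vanishes in positive degrees. Hence the projection $P\to N_n$ induces an isomorphism on homology. Conjugation by $e_{i,n+1}(a)$ fixes $g$, and adds to $v$ the $i$-th column of $a(1-g)$. So it preserves $P$ and commutes with the projection. It therefore acts trivially on $H_*(P)$, and $z$ comes from $H_*(P)$. The transpose of $P$ serves in the same way for $e_{n+1,j}(1)$.
\qed

Let $\Phi$ be the homotopy fibre of $BG^+\to BQ^+$.

\begin{proposition}
\label{Fibre}
The natural map $BN\to\Phi$ induces an isomorphism on mod $2$ homology.
\end{proposition}
\proof
Pull back the fibration $BG^+\to BQ^+$ to a fibration $\Phi\to E\to BQ$. The maps $E\to BG^+$ and $BG\to BG^+$ have acyclic homotopy fibres. So the map $BG\to E$, which lies over $BQ$, satisfies $H_*(E,BG)=0$.

The group $Q$ acts trivially on $H_*(\Phi)$, because $BQ^+$ is simply connected. It acts trivially on $H_*(BN)$ by Lemma \ref{TrivialAction}. Thus each $H_q(\Phi,BN)$ is an extension of two trivial $Q$-modules, and it has nonzero coinvariants unless it is zero. For the least $q$ with $H_q(\Phi,BN)\neq0$, the relative Serre spectral sequence would identify these coinvariants with $H_q(E,BG)=0$. So there is no such $q$.
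\qed

Let $Z$ be a finite complex. An element $f\in[Z,BG^+]$ determines a stable real vector bundle on $Z$, and we write $\xi(f)\in H^*(Z)$ for its characteristic classes.

\begin{definition}
An element $f\in[Z,BG^+]$ is a \defined{test class} if its image in $[Z,BQ^+]$ is zero.
\end{definition}

Sums and pullbacks of test classes are test classes.

\begin{corollary}
\label{Test}
If $\xi$ vanishes on $N$, then $\xi(f)=0$ for every test class $f$.
\end{corollary}
\proof
By Proposition \ref{Fibre}, the pullback of $\xi$ to $\Phi$ is zero. A test class lifts to a map $Z\to\Phi$.
\qed

\subsection{A supply of test classes}

We start from a form of Millson's example \cite{Mil}.

\begin{lemma}
\label{Surface}
There are a connected closed surface $\Sigma$, an even integer $n$, and a homomorphism $\sigma\colon\pi_1(\Sigma)\to N_n$, whose flat bundle $V_\sigma$ on $\Sigma$ has $w_2(V_\sigma)\neq0$.
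\end{lemma}
\proof
The Steinberg symbol $\{-1,-1\}\in K_2(A)=[S^2,BG^+]$ maps to the nonzero element of $\pi_2(BSO)$, and $K_2(\ZZ/m)=0$ since $m$ is odd \cite[\S\S 7--10]{Mln}. So this symbol is a test class with $w_2\neq0$. By Corollary \ref{Test}, $w_2$ does not vanish on $N$. It is therefore nonzero on some element of $H_2(N_n)$, and we may take $n$ even. Every mod $2$ homology class of degree two is represented by a closed surface, perhaps nonorientable. Let $\Sigma$ be a component on which $w_2$ is nonzero.
\qed

Write $u$ for the generator of $H^2(\Sigma)$. Fix $d\geq2$, let $L$ be the tautological line bundle on $\RR P^d$, and put $x=w_1(L)$.

\begin{proposition}
\label{Twist}
There is a test class $f_1$ on $\Sigma\times\RR P^d$ with
$$w(f_1) = 1+u\,(1+x^2+x^4+\cdots).$$
\end{proposition}
\proof
The fundamental group is $\pi_1(\Sigma)\times\{\pm1\}$. Since $n$ is even, it has two representations in $\SL_n(A)$,
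$$(\gamma,\epsilon)\mapsto\epsilon\cdot\sigma(\gamma), \qquad (\gamma,\epsilon)\mapsto\epsilon\cdot 1_n.$$
Let $f_1$ be the difference of their classes in $[\Sigma\times\RR P^d,BG^+]$. The two representations agree modulo $m$, so $f_1$ is a test class.

The stable bundle of $f_1$ is $V_\sigma\otimes L-L^{\oplus n}$. As $\Sigma$ has dimension two, $V_\sigma\cong H\oplus\RR^{n-2}$ for a plane bundle $H$ with $w(H)=1+u$. Hence
$$w(f_1)=\frac{w(H\otimes L)}{w(L\oplus L)} = \frac{1+u+x^2}{1+x^2} = 1+\frac{u}{1+x^2}.$$
\qed

\begin{thm}
\label{StableLower}
If $\xi\in H^*(BO)$ vanishes on $\SL(A,m)$, then $\xi\in J$.
\end{thm}
\proof
We may assume that $\xi$ is homogeneous, of degree at most $d$. Let $Z=(\Sigma\times\RR P^d)^d$, and let $f$ be the sum of the pullbacks of $f_1$ from the $d$ factors. Then $f$ is a test class, so $\xi(f)=0$ by Corollary \ref{Test}. With $u_a$ and $x_a$ denoting the classes from the $a$-th factor,
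\begin{equation}
\label{Total}
w(f)=\prod_{a=1}^d\left(1+u_a(1+x_a^2+x_a^4+\cdots)\right).
\end{equation}
This class has no terms of odd degree, and its square is $1$ because $u_a^2=0$. So every element of $J$ vanishes on $f$.

Suppose that $\xi\notin J$. Then $\xi\equiv\sum_{I\in\mathcal I}w_{2I}$ modulo $J$, for a nonempty collection $\mathcal I$. Choose $I=\{i_1,\ldots,i_r\}\in\mathcal I$ with $r$ minimal. Note that $r\leq d$ and $2i_s\leq d$ for all $s$. The monomials $\prod_a u_a^{e_a}x_a^{b_a}$ with $e_a\leq1$ and $b_a\leq d$ are linearly independent in $H^*(Z)$. We compute the coefficient in $\xi(f)$ of the monomial
$$\mu=\prod_{s=1}^r u_s\,x_s^{2i_s-2}.$$
By \eqref{Total}, for every $i \geq 1$,
$$w_{2i}(f)=\sum_{a=1}^d u_ax_a^{2i-2}+(\text{terms containing at least two of the } u_a).$$
If $\#I'>r$, every term of $w_{2I'}(f)$ contains more than $r$ of the $u_a$, so $\mu$ does not occur in it. If $\#I'=r$, the coefficient of $\mu$ in $w_{2I'}(f)$ counts the bijections $\phi\colon\{1,\ldots,r\}\to I'$ with $\phi(s)=i_s$ for all $s$. There is one such bijection if $I'=I$, and none otherwise. Thus $\mu$ occurs in $\xi(f)$ with coefficient $1$, which contradicts $\xi(f)=0$.
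\qed

\section{The classes which survive}
\label{Survive}

\subsection{Congruence subgroups of fixed rank}

Theorem \ref{StableLower} gives, for each level $m$, a rank in which a class outside $J$ is nonzero. We need a single rank which works for all levels. This is provided by the following case of the main result of Gan and Li \cite{GL} on the homology of congruence subgroups, viewed as an FI-module. Their bound is linear in $j$; a quadratic bound was found earlier in \cite{CMNR}.

\begin{thm}[Gan--Li]
\label{GanLi}
For each $j\geq0$ there is an integer $r(j)$, independent of $m$, with the following property. For all odd $m\geq3$ and all $n\geq r(j)$, the group $H_j(\GL_n(A,m))$ is spanned by the images of the groups $H_j(\GL_S(A,m))$. Here $S$ runs over the subsets of $\{1,\ldots,n\}$ of cardinality $r(j)$, and $\GL_S$ is the block subgroup on the coordinates in $S$.
\end{thm}

\begin{thm}
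\label{Lower}
Let $j\geq1$ and $n\geq\max(r(j)+1,3)$, and let $\Gamma\subset\SL_n(\ZZ[1/2])$ be any subgroup of finite index. Then
$$\ker\left(H^j(BO)\to H^j(\Gamma)\right)\subset J\cap H^j(BO).$$
Equality holds if $\Gamma\subset\SL_n(\ZZ[1/2],15)$.
\end{thm}
\proof
The last assertion follows from the first and Corollary \ref{Fifteen}.

Suppose that $\xi\in H^j(BO)$ vanishes on $\Gamma$. Since $n\geq3$, the congruence subgroup theorem \cite{BMS} shows that $\Gamma$ contains $\SL_n(A,m)$ for some odd $m$. We may take $m$ divisible by $7$. The powers of $2$ modulo $7$ are $1$, $2$ and $4$, so a unit of $A$ which is congruent to $1$ modulo $m$ is positive.

Put $r=r(j)$, and consider the embedding
$$\GL_r(A,m)\to\SL_n(A,m), \qquad g\mapsto\diag(g,\det(g)^{-1},1,\ldots,1).$$
The character $\det^{-1}$ takes positive values, so its real line bundle is trivial. Hence $\xi$ vanishes on $\GL_r(A,m)$, and so on every block subgroup $\GL_S(A,m)$ with $\#S=r$. By Theorem \ref{GanLi}, $\xi$ vanishes on $\GL_{n'}(A,m)$ for every $n'\geq r$. In particular it vanishes on $\SL(A,m)$. Theorem \ref{StableLower} gives $\xi\in J$.
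\qed

\subsection{Flat bundles over finite complexes}

\begin{thm}
\label{Main}
For $\xi\in H^*(BO;\FF_2)$, the following are equivalent.
\begin{enumerate}
\item The class $\xi$ lies in the ideal $J$ generated by the $w_{2i-1}$ and the $w_{2i}^2$, for $i\geq1$.
\item For every flat real vector bundle $V$ over a connected finite CW complex, $\xi(V)$ becomes zero on some finite cover.
\end{enumerate}
Moreover, for each $d$ there is a single flat bundle, over a finite aspherical complex, on which no class of degree at most $d$ outside $J$ is virtually zero.
\end{thm}
\proof
Theorem \ref{Upper}, applied to the holonomy of $V$, shows that (1) implies (2).

The converse follows from the last assertion. To prove that assertion, choose $n$ so that Theorem \ref{Lower} applies in all degrees $j\leq d$. By Borel and Serre \cite[\S 6]{BS}, $\SL_n(\ZZ[1/2])$ has a subgroup of finite index with a finite classifying complex $K$. Let $V$ be the standard flat bundle on $K$. Each connected finite cover of $K$ is a classifying space for a finite-index subgroup of $\SL_n(\ZZ[1/2])$, and Theorem \ref{Lower} applies to that subgroup.
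\qed

\section{Affine manifolds}
\label{Affine}

An \defined{affine manifold} is a manifold with an atlas whose transition maps are locally affine. Its tangent bundle is flat. The groups of Section \ref{Survive} are not discrete in $\SL_n(\RR)$, and to obtain closed affine manifolds we replace them by a cocompact lattice.

\subsection{A cocompact lattice}

Let $F=\QQ(\theta)$, where $\theta^3-3\theta+1=0$. This field has three real places $v_1,v_2,v_3$, and $\theta$ is positive at $v_1,v_2$ and negative at $v_3$. Let $\bG$ be the special unitary group of the Hermitian form $\sum_{i=1}^4 z_i\bar z_i$, for the quadratic extension $F(\sqrt\theta)/F$. Then
$$\bG(F_{v_1})\cong\bG(F_{v_2})\cong\SL_4(\RR), \qquad \bG(F_{v_3})\cong SU(4).$$
Fix a torsion-free subgroup $\Gamma\subset\bG(\mathcal O_F)$ of finite index, and let $\rho_1,\rho_2\colon\Gamma\to\SL_4(\RR)$ be its embeddings at $v_1$ and $v_2$. Since $\bG(F_{v_3})$ is compact, $\bG$ is anisotropic over $F$, and $\Gamma$ is a cocompact lattice in $\SL_4(\RR)\times\SL_4(\RR)$.

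For a finite set $S$ of places of $F$, let $\Ad_S$ be the ring of adeles away from $S$. Write $\Ad_f$ for the finite adeles. We use two published facts about $\bG$.
\begin{enumerate}
\item[(M)] If $S$ contains $v_2$, then a topological central extension of $\bG(\Ad_S)$ by $\RR/\ZZ$ which splits over $\bG(F)$ is trivial.
\item[(C)] The completion of $\bG(F)$, for the topology defined by the finite-index subgroups of $\Gamma$, is $\bG(\Ad_f)$.
\end{enumerate}
Fact (M) is the vanishing of the metaplectic kernel when $S$ contains a real place at which the group is not topologically simply connected; see \cite{PR1} and \cite[Theorem 3]{PR2}. Fact (C) is strong approximation together with the congruence subgroup property. For special unitary groups in at least four variables over a quadratic extension, of total real rank at least two, the congruence kernel is central by work of Rapinchuk and Tomanov, and the group of rational points has no proper noncentral normal subgroup \cite[Chapter 9]{PlR}. The congruence kernel is then dual to the metaplectic kernel \cite[Theorem 2]{PR2}, which is trivial by (M).

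The following proposition is an instance of the argument of Deligne \cite{Del}.

\begin{proposition}
\label{Persist}
For every subgroup $\Gamma'\subset\Gamma$ of finite index, $w_2(\rho_1|_{\Gamma'})\neq0$.
\end{proposition}
\proof
Let $\tilde G_1\to\bG(F_{v_1})$ be the connected double cover, and let $\tilde G_F\subset\tilde G_1$ be the preimage of $\bG(F)$. If $w_2(\rho_1|_{\Gamma'})=0$, there is a splitting $s\colon\Gamma'\to\tilde G_F$.

Two splittings over the same subgroup agree on a subgroup of index at most two, and $\bG(F)$ commensurates $\Gamma'$. So the groups $s(\Gamma'')$, with $\Gamma''$ of finite index in $\Gamma'$, form a base of neighborhoods of the identity for a group topology on $\tilde G_F$. By (C), the completion $\tilde G_f$ is a topological central extension of $\bG(\Ad_f)$ by $\{\pm1\}$.

Put $S=\{v_2,v_3\}$. The group
$$\tilde G=(\tilde G_1\times\tilde G_f)/\langle(-1,-1)\rangle$$
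is a double cover of $\bG(\Ad_S)$. The diagonal embedding of $\tilde G_F$ gives a splitting of this cover over $\bG(F)$. By (M), its pushout along $\{\pm1\}\to\RR/\ZZ$ is trivial. In other words, $\tilde G$ has a character which is nontrivial on the central subgroup $\{\pm1\}$. This is impossible, since that subgroup lies in the perfect group $\tilde G_1$.
\qed

\subsection{The manifolds}

Let $\mathcal P$ be the open cone of positive definite real symmetric $4\times4$ matrices, and define
$$\Omega=\mathcal P\times\mathcal P\times(\RR^4-\{0\})\subset\RR^{10}\times\RR^{10}\times\RR^4.$$
The group $\Gamma\times\ZZ^3$ acts linearly on $\Omega$. Writing $\gamma_i=\rho_i(\gamma)$, the action is
$$(\gamma,a,b,c)\cdot(p_1,p_2,y)=\left(2^a\,\gamma_1p_1\gamma_1^{\mathsf T},\ 2^b\,\gamma_2p_2\gamma_2^{\mathsf T},\ 2^c\,\gamma_1y\right).$$
Let $M$ be the quotient.

\begin{thm}
\label{NotSpin}
The space $M$ is a closed orientable affine manifold of dimension $24$. Every finite cover $M'$ of $M$ has $w_2(TM')\neq0$. In particular, no finite cover of $M$ is spin, or stably parallelizable.
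\end{thm}
\proof
We have $\mathcal P\cong\SL_4(\RR)/SO(4)\times\RR_{>0}$, with the second coordinate given by the determinant. Hence $\Gamma\times\ZZ^2$ acts freely, properly and cocompactly on $\mathcal P\times\mathcal P$. The space $M$ is a fibre bundle over the quotient, with fibre $(\RR^4-\{0\})/2^{\ZZ}\cong S^3\times S^1$. So $M$ is a closed manifold, covered by $\Omega$. The deck transformations are linear with positive determinant, so $M$ is affine and orientable. Since $\Omega$ is simply connected, $\pi_1(M)=\Gamma\times\ZZ^3$.

The tangent bundle is the flat bundle of the linear action $\tau$ on $\RR^{24}$, and
$$\tau|_\Gamma=\Sym^2\rho_1\oplus\Sym^2\rho_2\oplus\rho_1.$$
A generator of $\pi_1(\SL_4(\RR))$ is a full rotation of a coordinate plane. On $\Sym^2\RR^4$ it rotates one plane twice and two planes once, and fixes a complement. The total number of turns is even, so this loop is contractible in $\SL_{10}(\RR)$. Therefore $w_2(\Sym^2\rho_i)=0$, and
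$$w_2(\tau|_\Gamma)=w_2(\rho_1).$$

Let $M'$ be a connected finite cover, with fundamental group $\pi'$. The restriction of $w_2(\tau|_{\pi'})$ to $\pi'\cap\Gamma$ is nonzero by Proposition \ref{Persist}. The map $H^2(\pi')\to H^2(M')$ is injective, because a classifying space for $\pi'$ is obtained from $M'$ by attaching cells of dimension at least three. Thus $w_2(TM')\neq0$.
\qed

\begin{corollary}
\label{AffineClasses}
Let $i\geq1$. The class $w_i$ is virtually zero on the tangent bundle of every closed affine manifold if and only if $i$ is odd.
\end{corollary}
\proof
For odd $i$, apply Theorem \ref{Main}. For $i=2k$, consider the closed affine manifold $M^k$. Each of its connected finite covers is covered by $(M')^k$, for some finite cover $M'$ of $M$. The K\"unneth component of $w_{2k}(T(M')^k)$ in $H^2(M')^{\otimes k}$ is $w_2(TM')^{\otimes k}$, which is nonzero by Theorem \ref{NotSpin}.
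\qed

\begin{remark}
The radial vector field on $\Omega$ descends to $M$ and has no zeros. So these manifolds have Euler characteristic zero, in agreement with Chern's conjecture. Note also that Corollary \ref{AffineClasses} treats the individual classes $w_i$. We have not determined whether every polynomial outside $J$ survives on the tangent bundle of some closed affine manifold.
\end{remark}

\begin{thebibliography}{CMNR18}

\bibitem[BCR98]{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[BMS67]{BMS} H.~Bass, J.~Milnor and J.-P.~Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ $(n\geq3)$ and $\mathrm{Sp}_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES \textbf{33} (1967), 59--137.

\bibitem[BS76]{BS} A.~Borel and J.-P.~Serre, \emph{Cohomologie d'immeubles et de groupes $S$-arithm\'etiques}, Topology \textbf{15} (1976), 211--232.

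\bibitem[Cal15]{Cal} F.~Calegari, \emph{The stable homology of congruence subgroups}, Geom. Topol. \textbf{19} (2015), 3149--3191.

\bibitem[Cha84]{Cha} R.~Charney, \emph{A note on excision in K-theory}, in Algebraic K-theory, number theory, geometry and analysis, Lecture Notes in Math. 1046, Springer, 1984, 47--54.

\bibitem[CMNR18]{CMNR} T.~Church, J.~Miller, R.~Nagpal and J.~Reinhold, \emph{Linear and quadratic ranges in representation stability}, Adv. Math. \textbf{333} (2018), 1--40.

\bibitem[Cox79]{Cox} D.~A.~Cox, \emph{The \'etale homotopy type of varieties over $\RR$}, Proc. Amer. Math. Soc. \textbf{76} (1979), 17--22.

\bibitem[Del78]{Del} P.~Deligne, \emph{Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris S\'er. A \textbf{287} (1978), 203--208.

\bibitem[DS75]{DS} P.~Deligne and D.~Sullivan, \emph{Fibr\'es vectoriels complexes \`a groupe structural discret}, C. R. Acad. Sci. Paris S\'er. A \textbf{281} (1975), 1081--1083.

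\bibitem[GH81]{GH} W.~M.~Goldman and M.~W.~Hirsch, \emph{Flat bundles with solvable holonomy}, Proc. Amer. Math. Soc. \textbf{82} (1981), 491--494.

\bibitem[GL19]{GL} W.~L.~Gan and L.~Li, \emph{Linear stable range for homology of congruence subgroups via FI-modules}, Selecta Math. (N.S.) \textbf{25} (2019), article 55.

\bibitem[Gro68]{Gro} A.~Grothendieck, \emph{Classes de Chern et repr\'esentations lin\'eaires des groupes discrets}, in Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968, 215--305.

\bibitem[Kah87]{Kah} B.~Kahn, \emph{Construction de classes de Chern \'equivariantes pour un fibr\'e vectoriel R\'eel}, Comm. Algebra \textbf{15} (1987), 695--711.

\bibitem[Mil79]{Mil} J.~J.~Millson, \emph{Real vector bundles with discrete structure group}, Topology \textbf{18} (1979), 83--89.

\bibitem[Mln71]{Mln} J.~Milnor, \emph{Introduction to algebraic K-theory}, Ann. of Math. Studies 72, Princeton University Press, 1971.

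\bibitem[PlR94]{PlR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[PR96]{PR1} G.~Prasad and A.~S.~Rapinchuk, \emph{Computation of the metaplectic kernel}, Publ. Math. IH\'ES \textbf{84} (1996), 91--187.

\bibitem[PR08]{PR2} G.~Prasad and A.~S.~Rapinchuk, \emph{Developments on the congruence subgroup problem after the work of Bass, Milnor and Serre}, arXiv:0809.1622.

\bibitem[Sou79]{Sou} C.~Soul\'e, \emph{K-th\'eorie des anneaux d'entiers de corps de nombres et cohomologie \'etale}, Invent. Math. \textbf{55} (1979), 251--295.

\bibitem[Wei13]{Wei} C.~A.~Weibel, \emph{The K-book: an introduction to algebraic K-theory}, Grad. Stud. Math. 145, Amer. Math. Soc., 2013.

\end{thebibliography}

\end{document}
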